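\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage{fullpage,amsmath,amsthm,amsfonts,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\hyp}{{\rm hyp}}
\newcommand{\id}{{\rm id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sms}{\smallsetminus}
\newcommand{\ol}{\overline}

\newtheorem{Defi}{Definition}[section]
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
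\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Example}[Defi]{Example}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}
\title{Classification of primitive Teichm\"uller curves in the
hyperelliptic components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the geometrically primitive Teichm\"uller curves in the
hyperelliptic components of the strata of abelian differentials, with no
hypothesis on the trace field. For two zeros and any genus $g \geq 2$ the
only one comes from the regular $(4g+2)$-gon. For one zero and any
$g \geq 3$ there are exactly two, which come from the regular $4g$-gon and
the double regular $(2g+1)$-gon.
\newline
It follows that every Teichm\"uller curve in these components has an
abelian trace field.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a compact Riemann surface of genus $g \geq 2$ and $\omega \neq 0$
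a holomorphic one-form on $X$. If the $\GL_2^+(\RR)$-orbit of $(X,\omega)$
projects to an algebraic curve in $M_g$, this curve is a
{\em Teichm\"uller curve} and $(X,\omega)$ is a {\em Veech surface}. A pair
$(X,\omega)$ is {\em (geometrically) primitive} if $\omega$ is not pulled
back from a surface of lower genus. Every Veech surface covers a torus or a
primitive Veech surface, so the basic problem is to list the primitive
ones. A Veech surface is {\em algebraically primitive} if its trace field
has the largest possible degree, namely $g$. This implies primitivity, but
for $g \geq 3$ it is a stronger condition.
\par
In genus two the list is known. The stratum $\Omega M_2(2)$ contains
infinitely many primitive Teichm\"uller curves (\cite{Ca04},
\cite{McM03}), classified in \cite{McM05}, and the regular decagon gives
the only one in $\Omega M_2(1,1)$ (\cite{McM06}). In higher genus the
counterparts of these two strata are the hyperelliptic components
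$\Omega M_g(2g-2)^\hyp$ and $\Omega M_g(g-1,g-1)^\hyp$.
\par
M\"oller proved in \cite{Mo08} that $\Omega M_g(g-1,g-1)^\hyp$ contains
only finitely many algebraically primitive Teichm\"uller curves. Finiteness
theorems for other strata followed in \cite{BM12}, \cite{MW15} and
\cite{BHM16}, and Eskin, Filip and Wright \cite{EFW18} obtained finiteness
in each genus for all trace fields of degree at least three. Combined with
the work of Apisa (\cite{Ap18}, \cite{Ap19}) their results show that a
hyperelliptic component of genus $g \geq 3$ contains only finitely many
primitive Teichm\"uller curves. These arguments do not determine the
finite set, and its computation is the problem left open in \cite{Ap19}.
\par
Explicit lists have been obtained for algebraically primitive curves.
Winsor \cite{Wi22} treated $\Omega M_3(2,2)^\hyp$. Lee recently treated
$\Omega M_g(g-1,g-1)^\hyp$ for $g\geq 3$ (\cite{Le26a}) and
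$\Omega M_g(2g-2)^\hyp$ for $g \geq 5$ (\cite{Le26b}). In all these cases
only the polygons of Veech (\cite{Ve89}, \cite{Ve92}) occur. The proofs
study the cusps and rely on a trace field of degree $g$. We remove the
hypothesis on the trace field and obtain the complete list in both
components.
\par
\medskip
{\bf Theorem \ref{mainTHM}:} i) For each $g \geq 2$ the component
$\Omega M_g(g-1,g-1)^\hyp$ contains exactly one primitive Teichm\"uller
curve. It is generated by the regular $(4g+2)$-gon.
\newline
ii) For each $g \geq 3$ the component $\Omega M_g(2g-2)^\hyp$ contains
exactly two primitive Teichm\"uller curves. They are generated by the
regular $4g$-gon and by the double regular $(2g+1)$-gon.
\par
\medskip
The proof does not use the finiteness and classification theorems quoted
above. In particular it gives a new proof of the uniqueness of the
decagon. It takes place at interior points of the Teichm\"uller curve and
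has the following steps.
\begin{itemize}
\item[i)] We fix one Galois conjugate of the generating form. It equals
$p\,\omega$ for a polynomial $p$ on the hyperelliptic quotient. The
Harder--Narasimhan filtration computed by Yu and Zuo \cite{YZ13} relates
the degree of $p$ to the number of critical points of the conjugate period
map, and this number is positive (Lemma \ref{HNLemma}). The idea of
comparing this filtration with the eigenforms is due to Bainbridge,
Habegger and M\"oller \cite{BHM16}, and it is also Lee's starting point.
\item[ii)] Near a critical point the family is a Schiffer variation
supported at the zeros of $p$. The Taylor coefficients of the conjugate
abelian integral yield meromorphic functions on the central fibre. Lagrange
inversion gives their polar parts, while the filtration and the torsion
condition of \cite{Mo06b} bound them at infinity (Section
\ref{critsection}).
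\item[iii)] Except for one type of critical point, these conditions force
the central fibre to be a regular or double regular polygon (Prop.\
\ref{rigidProp} and Section \ref{rigidproof}).
\item[iv)] If all critical points are of the exceptional type, a degree
count shows that the curve lies in $\Omega M_2(2)$ (Prop.\ \ref{excProp}).
\end{itemize}
\par
The first consequence extends the statement on trace fields in \cite{Mo08}
to all Teichm\"uller curves in the two components. The second one uses
Apisa's theorem.
\par
\medskip
{\bf Corollary \ref{tracecor}:} Up to the action of $\GL_2^+(\RR)$, a
Veech surface in a hyperelliptic component covers a torus, a Veech surface
in $\Omega M_2(2)$, a regular polygon or a double regular polygon. Its
trace field is abelian.
\par
\medskip
{\bf Corollary \ref{densecor}:} In a hyperelliptic component of genus
$g \geq 3$ the $\GL_2^+(\RR)$-orbit of a primitive pair $(X,\omega)$ is
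dense, unless it contains one of the polygons of Theorem \ref{mainTHM}.
\par
\medskip
Sorting the torus covers into orbits is a different problem, which we do
not address.

\section{Notation} \label{Not}

{\bf The hyperelliptic components}
\newline
For $n \geq 5$ let $\Omega_n$ be the set of pairs
$$ X:\ y^2 = P(x), \qquad \omega = dx/y, $$
where $P$ has degree $n$ and simple roots. This is the component
$\Omega M_g(2g-2)^\hyp$ if $n = 2g+1$ and the component
$\Omega M_g(g-1,g-1)^\hyp$ if $n=2g+2$ (\cite{KZ03}). The zeros of
$\omega$ are the points {\em at infinity}. All other points are called
{\em finite}. We write $\iota$ for the hyperelliptic involution.
\par
Up to scaling $\omega$, the regular $(2n-2)$-gon with opposite sides
identified is given by $P = x^n+x$. For $n$ odd the double regular $n$-gon
is given by $P = x^n+1$. These are Veech surfaces, and their affine groups
are the triangle groups $\Delta(n-1,\infty,\infty)$ and
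$\Delta(2,n,\infty)$ respectively (\cite{Ve89}, \cite{Ve92}).
\par
\medskip
{\bf Functions on $X$}
\newline
{\em A prime always denotes the derivative in the flat coordinate}, that
is $F' = dF/\omega$. Its iterates are written $F^{(k)}$, and the
derivative with respect to $x$ is written $F_x$. Thus $x'=y$. The words
`even' and `odd' refer to $\iota$, and `polynomial' means polynomial in
$x$ unless another variable is named. An even meromorphic function without
finite poles is a polynomial, and an odd one is $y$ times a polynomial.
Estimates $O(x^k)$ are taken at infinity. For $k \geq 0$ let
$$ V_k = \{ v \text{ odd and meromorphic on } X \,:\,
v\,\omega = O(x^{-k-1})\,dx \}.$$

\begin{Lemma} \label{vanish}
Let $v \in V_k$.
\newline
a) If $Dv$ has no finite poles for some polynomial $D \neq 0$ of degree at
most $k$, then $v=0$.
\newline
b) If $k \geq 1$ and $v\,\omega$ has no residues at finite points, then
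$v = \chi'$ for some $\chi \in \CC(x)$ with $\chi = O(x^{-k})$.
\end{Lemma}

{\bf Proof:} In a) we have $v\,\omega = A\,dx/D$ for a polynomial $A$, and
$A = O(x^{-1})$. In b) we integrate the rational differential $v\,\omega$
on the $x$-line, starting at infinity. \hfill $\Box$

\begin{Lemma} \label{coverLemma}
Let $(X,\omega)$ be primitive and let $\pi$ be a non-constant polynomial
with $(\pi')^2 \in \CC(\pi)$. Then $\deg \pi = 1$.
\end{Lemma}

{\bf Proof:} Since $\pi'$ is odd, the field $\CC(\pi,\pi')$ is quadratic
over $\CC(\pi)$. It therefore defines a quotient of $X$ of degree
$\deg \pi$, and $\omega = d\pi/\pi'$ is pulled back from this quotient.
\hfill $\Box$
\par
\medskip
{\bf The family over a Teichm\"uller curve}
\newline
Consider a Teichm\"uller curve in $\Omega_n$ with trace field $K$. We have
$K=\QQ$ exactly for torus covers (\cite{GJ00}). We pass to a finite
unramified cover $C$ that carries a universal family
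$f: \mathcal{X} \to C$ with stable model $\ol{\mathcal{X}} \to \ol{C}$,
such that the Weierstra\ss\ points and the zeros of $\omega$ are sections.
By \cite{Mo06a} (see also \cite{Mo06b} Section 2) the field $K$ is totally
real and there is an orthogonal decomposition of polarized variations of
Hodge structures
\begin{equation} \label{VHS}
R^1 f_* \RR = \bigoplus_{\sigma: K \to \RR} \LL_\sigma \oplus \MM .
\end{equation}
Here $\LL_\id$ is spanned by the real and imaginary parts of $\omega$, and
the $\LL_\sigma$ are its Galois conjugates. Let $\cH$ and $\cH_\sigma$ be
the Deligne extensions to $\ol{C}$ of the flat bundles associated with
$R^1f_*\RR$ and $\LL_\sigma$. Let $\cL_\sigma \subset \cH_\sigma$ be the
$(1,0)$-part and put $\cL = \cL_\id$. The Kodaira--Spencer map
\begin{equation} \label{KS}
\cL_\sigma \longrightarrow \cL_\sigma^{-1} \otimes
\Omega^1_{\ol{C}}(\log (\ol{C} \sms C))
\end{equation}
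is an isomorphism for $\sigma = \id$ (loc.\ cit.). In particular
$\deg \cL > 0$.
\par
\medskip
{\bf Torsion}
\newline
The difference of any two sections of $f$ is torsion in the factor of the
Jacobian that corresponds to $\bigoplus \LL_\sigma$ (\cite{Mo06b} Thm.\
3.1 and Thm.\ 3.3). We use this as follows. Over a disc in $C$ take a
continuous family of paths from a Weierstra\ss\ point to a point at
infinity. Then the integral of a section of $\cL_\sigma$ along these paths
equals its period over a constant class in $H_1(X,\QQ)$.
\par
\medskip
{\bf The filtration by degree}
\newline
A singular fibre is obtained by pinching the core curves of the cylinders
in a periodic direction. The limit of $\omega$ has a simple pole at each
node and keeps its zeros, so by stability each component contains a zero.
The zeros form one $\iota$-orbit. Hence the quotient of the fibre by
$\iota$ is irreducible, and $\ol{\mathcal X}/\iota$ is a $\PP^1$-bundle
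over $\ol{C}$ with a section at infinity. For each $k \geq 0$ the forms
$q(x)\,\omega$ with $\deg q \leq k$ therefore make up a vector bundle
$\cP_k$ on all of $\ol{C}$. Let $s_1$ be a section of zeros of $\omega$.
The leading coefficient along $s_1$ and the adjunction formula give
\begin{equation} \label{degrees}
\deg (\cP_k/\cP_{k-1}) = \deg \cL - k\theta, \qquad \text{where} \quad
\theta = \frac{2 \deg \cL}{n-2} > 0.
\end{equation}
Indeed, if $x$ has a pole of order $e \in \{1,2\}$ along $s_1$, then
$\cP_k/\cP_{k-1} \cong \cL \otimes s_1^*\cO(ke s_1)$ and
$e\, s_1^2 = -\theta$. The bundle $\cP_{g-1}$ is the Hodge bundle, and
$\cL = \cP_0 \subset \dots \subset \cP_{g-1}$ is its Harder--Narasimhan
filtration (\cite{YZ13} Prop.\ 5.5 and Thm.\ 5.6). Part a) of the next
lemma is the argument of \cite{BHM16} Section 4.

\begin{Lemma} \label{HNLemma}
For $\sigma \neq \id$ there is an integer $d$ with $1 \leq d \leq g-1$
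such that the following holds with $h = n-2-d > d$.
\newline
a) $\cL_\sigma$ lies in $\cP_d$ and maps isomorphically onto
$\cP_d/\cP_{d-1}$.
\newline
b) On a smooth fibre each class in $\cH_\sigma$ is represented by a unique
form $q\,\omega$ without residues and with $\deg q \leq h$. The degree
equals $h$ unless the class lies in $\cL_\sigma$. This defines a morphism
$\cH_\sigma \to \cP_h$ over all of $\ol{C}$.
\newline
c) The map (\ref{KS}) has exactly $2d\theta$ zeros, counted with
multiplicity, and none of them is a cusp.
\end{Lemma}

{\bf Proof:} The Harder--Narasimhan filtration of a direct sum is the sum
of the filtrations of the summands. Applied to (\ref{VHS}) this gives a),
where $d \neq 0$ because $\cP_0 = \cL$. It also shows that $\cP_{d-1}$
lies in the sum of the other summands, so that it is orthogonal to
$\cH_\sigma$.
\par
Let $\cP^0 \subset \cP_{n-2}$ be the subbundle of forms without residues
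at infinity. It has rank $2g$. The periods of its local sections grow at
most logarithmically at the cusps, so taking cohomology classes defines a
morphism $\cP^0 \to \cH$. It is the identity on the Hodge bundle. For
$i \leq g-1$ the cup product of $q\,\omega$ and $x^i\omega$ is, up to a
constant factor, the sum of the residues of $(\int q\,\omega)\,x^i\omega$
at infinity. On every fibre this sum is zero if $i + \deg q < n-2$ and
non-zero if $i+\deg q = n-2$. Hence $\cP^0/\cP_{g-1}$ maps isomorphically
onto $\cH/\cP_{g-1} = \cP_{g-1}^\vee$, and $\cP^0 \cong \cH$. The same
computation shows that the classes orthogonal to $\cP_{d-1}$ have degree
at most $h$, and that the degree is $h$ if the product with $\cL_\sigma$
is non-zero. This proves b).
\par
The monodromy of $\LL_\sigma$ around a cusp is unipotent and non-trivial,
being Galois conjugate to that of $\LL_\id$. So (\ref{KS}) does not vanish
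at the cusps. Its number of zeros is
$2\deg \cL - 2 \deg \cL_\sigma = 2d\theta$. \hfill $\Box$

\section{Critical points} \label{critsection}

From now on we suppose $K \neq \QQ$ and fix $\sigma \neq \id$. A zero of
(\ref{KS}) is called a {\em critical point}. By Lemma \ref{HNLemma} there
is at least one. In this section we fix a critical point, denote its fibre
by $(X,\omega)$ and its multiplicity by $j \geq 1$, and put $J = j+1$.
\par
Choose a flat section $\beta$ of $\LL_\id \otimes \CC$ that is not
proportional to $[\omega]$. There are a local coordinate $\tau$ on $C$,
centred at the critical point, and a generator $\omega_\tau$ of $\cL$ with
class $[\omega] + \tau\beta$. Let $p\,\omega$ generate the fibre of
$\cL_\sigma$ at $\tau=0$, so that $\deg p = d$. Complete
$\alpha = [p\,\omega]$ to a flat basis $\alpha, \tilde\alpha$ of
$\LL_\sigma \otimes \CC$. After scaling $\tilde\alpha$, the bundle
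$\cL_\sigma$ is generated by
$$ \alpha + \phi(\tau)\,\tilde\alpha, \qquad \text{where} \quad
\phi(\tau) = \sum_{N} \phi_N \tau^N = \tau^J + O(\tau^{J+1}). $$
We represent $\alpha$ and $\tilde\alpha$ on each fibre $X_\tau$ as in
Lemma \ref{HNLemma} b). On $X$ the class $\tilde\alpha$ is represented by
$\tilde p\,\omega$ with $\deg \tilde p = h$.
\par
On the universal cover of the family over a small disc let $\bz$, $\bu$
and $\tilde\bu$ be the fibrewise primitives of $\omega_\tau$ and of these
two representatives. We normalize them to vanish along a fixed lift of a
finite Weierstra\ss\ section, so that they are odd. Then
$\bw = \bu + \phi\,\tilde\bu$ is a primitive of the generator of
$\cL_\sigma$. By the torsion condition, the value of $\bz$ along any lift
of a section at infinity is an affine function of $\tau$, and the value of
$\bw$ is an affine function of $\phi(\tau)$. The same is true of their
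periods.
\par
Let $z$ be the restriction of $\bz$ to $\tau=0$. Let $\zeta$ be the
derivative of $\bz$ with respect to $\tau$ at constant $\bw$, restricted
to $\tau = 0$. If a dot denotes $\partial/\partial\tau$ at $\tau=0$ for an
arbitrary local fibre coordinate, then
\begin{equation} \label{zetadef}
\zeta = \dot\bz - \dot\bw/p.
\end{equation}

\begin{Lemma} \label{zetaLemma}
The function $\zeta$ is an odd abelian integral on $X$ with periods
$\beta$. The product $p\zeta$ has no finite poles, and $\zeta'$ is a
rational function of $x$ that is bounded at infinity. If $Z \subset X$
denotes the set of poles of $\zeta$, then
\begin{equation} \label{area}
\sum_{r \in Z} \Res_r (\zeta\,\omega) \neq 0.
\end{equation}
Moreover there are holomorphic maps $\Phi_\tau: X \sms Z \to X_\tau$,
defined on any given compact subset for small $\tau$ and holomorphic in
$\tau$, such that $\Phi_0$ is the inclusion and
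$$ \bz \circ \Phi_\tau = z + \tau \zeta.$$
They commute with $\iota$ and preserve the points at infinity.
\end{Lemma}

{\bf Proof:} Since $J \geq 2$, the periods of $\bw$ and its values at
infinity have derivative zero at $\tau=0$. So (\ref{zetadef}) shows that
$\zeta$ has periods $\beta$ and that $p\zeta$ has no finite poles. Near a
section at infinity choose a fibre coordinate $s$ with
$\bz = k_0 + k_1\tau + s^\ell$. There $\dot \bw/p = O(s^\ell)$, hence
$\zeta = k_1 + O(s^\ell)$ and $\zeta'$ is bounded. The sum in (\ref{area})
is a non-zero multiple of the cup product of $\beta$ and $[\omega]$.
\par
At a finite point outside $Z$ the implicit function theorem defines
$\Phi_\tau$. At infinity we have
$z+\tau\zeta = k_0+k_1\tau + s^\ell(1+\tau H(s))$ with $H$ holomorphic,
and we take $s \mapsto s(1+\tau H(s))^{1/\ell}$. These local solutions are
unique. They therefore glue, commute with $\iota$, and descend from the
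universal cover, because $\bz$ and $z+\tau\zeta$ have the same periods.
\hfill $\Box$
\par
\medskip
Replacing $\beta$ by $k\beta + k'[\omega]$, where $k \neq 0$ and $k'$ are
constants, replaces $\zeta$ by $k\zeta + k'z$. We will use this freedom in
Section \ref{rigidproof}.
\par
We pull back $\bu$, $\tilde\bu$ and $\bw$ by $\Phi_\tau$ and expand the
results as
$$ u = \sum_{N \geq 0} u_N \tau^N, \qquad
\tilde u = \sum_{N \geq 0} \tilde u_N \tau^N, \qquad
w = u + \phi\,\tilde u = \sum_{N \geq 0} w_N \tau^N. $$
Thus $u_0' = w_0' = p$, $\tilde u_0' = \tilde p$ and
$w_J = u_J + \tilde u_0$. For $N \geq 1$ we put
$$ v_N = w_N - \phi_N w_J. $$
Near $r \in Z$ the pair $(\tau,\bz)$ is a coordinate system on the total
space. So each of the series $F \in \{u,\tilde u,w\}$ has the form
\begin{equation} \label{local}
F = U(\tau, z+\tau\zeta)
\end{equation}
for a holomorphic germ $U$. This property is not affected by adding
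constants to $z$ or $\zeta$, and in local computations we take $z(r)=0$.
By (\ref{local}) the coefficients $F_N$ are meromorphic at $r$. Lagrange's
inversion formula gives
$$ U(\tau,z) = F + \sum_{k \geq 1} \frac{(-\tau)^k}{k!}
(\zeta^k F')^{(k-1)}.$$
We write $\sim$ for equality of polar parts at the points of $Z$. Since
$U$ is holomorphic we obtain
\begin{equation} \label{Lag}
F_N \sim \sum_{k=1}^N \frac{(-1)^{k-1}}{k!}\,
(\zeta^k F_{N-k}')^{(k-1)}.
\end{equation}
The behaviour at infinity is as follows.

\begin{Lemma} \label{growth}
For $N \geq 1$ we have $u_N, \tilde u_N \in V_d$ and $v_N \in V_h$, and
all finite poles of these functions lie in $Z$. Moreover $w_J' = O(x^d)$.
\end{Lemma}

{\bf Proof:} The periods of $\bu$ and $\tilde\bu$ do not depend on $\tau$.
Hence $u_N$ and $\tilde u_N$ are single-valued and odd for $N \geq 1$. So
is $v_N$, because $\tilde u_0$ cancels in its definition. At infinity $u$
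and $\tilde u$ are $O(x^{h+1}/y)$, and $h+1-n = -d-1$. The series $w$ is
an affine function of $\phi(\tau)$ plus $O(x^{d+1}/y)$. This gives
$w_J' = O(x^d)$ and $v_N = O(x^{d+1}/y)$, and $d+1-n=-h-1$.
\hfill $\Box$

\begin{Prop} \label{first}
a) We have $u_N = w_N = 0$ for $0<N<J$, and $u_J$ is a non-zero constant
multiple of $(1/p)'$.
\newline
b) The zero divisor of $p$ on $X$ is $j$ times the polar divisor of
$\zeta$. If $j \geq 2$ the poles of $\zeta$ are simple.
\newline
c) After adding a multiple of $\alpha$ to $\tilde\alpha$ we have
$\tilde u_N = 0$ for $0<N \leq J$, and $\tilde p\,\zeta^J$ has no finite
poles.
\end{Prop}

{\bf Proof:} Let $\mu_r$ be the pole order of $\zeta$ at $r$. Let $F$ be
$u$ or $\tilde u$ and put $q = F_0'$. If $F_1 = \dots = F_k=0$, then
$q\zeta^k \sim 0$ by (\ref{Lag}). As $Z$ is not empty by (\ref{area}),
there is a smallest $N \geq 1$ with $F_N \neq 0$. We have
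$F_1 \sim q\zeta$, so $pF_1$ has no finite poles and $F_1=0$ by Lemma
\ref{vanish}. Hence $N \geq 2$. By (\ref{Lag}) and Lemma \ref{vanish} we
can now write $F_N = \chi'$ with
$$ \chi = O(x^{-d}), \qquad
\chi \sim \frac{(-1)^{N-1}}{N!} (q\zeta^N)^{(N-2)}. $$
The function $\chi$ has at least $2d$ zeros on $X$. Since
$q\zeta^{N-1} \sim 0$, its pole order at $r$ is at most $\mu_r+N-2$.
Therefore
\begin{equation} \label{count}
2d \leq \sum_{r \in Z} (\mu_r + N-2).
\end{equation}
For $F=u$ we have $q=p$ and we can continue with
$$ \sum_{r \in Z} (\mu_r + N-2) \leq \sum_{r \in Z} (N-1)\mu_r
\leq \sum_{r \in Z} \ord_r p \leq 2d. $$
So equality holds throughout. It follows that $(N-2)(\mu_r-1)=0$, that the
zero divisor of $p$ is $N-1$ times the polar divisor of $\zeta$, and that
$p\chi$ is a bounded polynomial. Thus $u_N$ is a non-zero multiple of
$(1/p)'$.
\par
If $N<J$, then $u_N = v_N \in V_h$. This is impossible since $h>d$. If
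$N>J$, then $w_J' = \tilde p$ has degree $h>d$, contrary to Lemma
\ref{growth}. So $N=J$, and a) and b) follow.
\par
For $F = \tilde u$ the inequality (\ref{count}) now gives $N \geq J$. If
$N=J$, then $p\chi$ is again constant, so $\tilde u_J = k u_J$ for some
$k \in \CC$. We replace $\tilde\alpha$ by $\tilde\alpha - k\alpha$. This
divides $\phi$ and $\bw$ by $1+k\phi$ and does not change $\zeta$. It
makes $\tilde u_J$ vanish, which proves c). \hfill $\Box$
\par
\medskip
We always choose $\tilde\alpha$ as in c). This determines $\tilde p$ up to
a constant factor, independently of $\beta$, because $p\zeta^J$ does have
finite poles.

\begin{Defi}
A critical point is {\em exceptional} if $j \leq 2$ and $\tilde p$ is a
constant multiple of $p^2$.
\end{Defi}

\begin{Example} {\rm In genus two we have $d=1$, hence $j \leq 2$. In
$\Omega M_2(2)$ we have $h=2$, and by Prop.\ \ref{first} all critical
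points are exceptional. In $\Omega M_2(1,1)$ we have $h=3$ and none is
exceptional.}
\end{Example}

\section{Primitive Teichm\"uller curves in the hyperelliptic components}
\label{mainsec}

\begin{Thm} \label{mainTHM}
i) For each $g \geq 2$ the component $\Omega M_g(g-1,g-1)^\hyp$ contains
exactly one primitive Teichm\"uller curve. It is generated by the regular
$(4g+2)$-gon.
\newline
ii) For each $g \geq 3$ the component $\Omega M_g(2g-2)^\hyp$ contains
exactly two primitive Teichm\"uller curves. They are generated by the
regular $4g$-gon and by the double regular $(2g+1)$-gon.
\end{Thm}

The theorem rests on two propositions, one for each kind of critical
point. The first is local on $C$. We postpone its proof to Section
\ref{rigidproof}.

\begin{Prop} \label{rigidProp}
Let $(X,\omega)$ be the fibre over a non-exceptional critical point of a
primitive Teichm\"uller curve in $\Omega_n$. Then, up to isomorphism and
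scaling of $\omega$, either $P = x^n+x$, or $n$ is odd and $P = x^n+1$.
\end{Prop}

\begin{Prop} \label{excProp}
If all critical points of a primitive Teichm\"uller curve in $\Omega_n$
are exceptional, then $n=5$.
\end{Prop}

{\bf Proof:} Since critical points exist we have $h=2d$, that is
$n-2=3d$. We first show that $\tilde p$ remains a quadratic polynomial in
$p$ along the whole curve.
\par
If $\omega_\tau$ and $\bp\,\omega_\tau$ are local generators of $\cL$ and
$\cL_\sigma$, the forms $\omega_\tau$, $\bp\,\omega_\tau$ and
$\bp^2\omega_\tau$ have degrees exactly $0$, $d$ and $2d$ on every fibre
over $\ol{C}$. They span a subbundle of $\cP_{2d}$. Let $\cQ$ be the
quotient. It is filtered by the images of the $\cP_k$, with graded pieces
$\cP_k/\cP_{k-1}$ for $0<k<2d$, $k \neq d$. Lemma \ref{HNLemma} b)
provides a morphism
$$ \psi: \cH_\sigma/\cL_\sigma \cong \cL_\sigma^{-1} \longrightarrow \cQ,
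$$
which by hypothesis vanishes at every critical point.
\par
Suppose $\psi \neq 0$. Let $k$ be minimal such that $\psi$ takes values in
the image of $\cP_k$. We have
$\deg \cL_\sigma^{-1} = d\theta - \deg\cL = \deg \cL - 2d\theta$. By
(\ref{degrees}) the morphism $\psi$ has at most $(2d-k)\theta$ zeros,
counted with multiplicity. Since all multiplicities $j$ are at most two,
there are at least $d\theta$ distinct critical points. Hence $k \leq d$,
and so $k<d$.
\par
Whether or not $\psi$ is zero, we thus have near each critical point an
identity
\begin{equation} \label{quadratic}
\frac{\tilde u'}{1+\tau\zeta'} =
a_2(\tau) \Bigl(\frac{w'}{1+\tau\zeta'}\Bigr)^2 +
a_1(\tau)\, \frac{w'}{1+\tau\zeta'} + \tau\, \bq \circ \Phi_\tau.
\end{equation}
Here the two fractions are the pullbacks of the fibrewise derivatives
$d\tilde\bu/d\bz$ and $d\bw/d\bz$, and $\bq$ is a holomorphic family of
polynomials of degree less than $d$. Moreover $a_2(0) \neq 0$ and
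$a_1(0)=0$. The coefficient of $\tau$ in (\ref{quadratic}) gives
\begin{equation} \label{order1}
a_2(0)\, p^2 \zeta' = \dot a_2\, p^2 + \dot a_1\, p + \bq|_{\tau=0}.
\end{equation}
If $j=2$, then $p\zeta'$ is a polynomial by Prop.\ \ref{first} b). So $p$
divides $\bq|_{\tau=0}$, which must then be zero. Hence $\psi$ vanishes to
order at least $j$ at every critical point. These orders add up to
$2d\theta > (2d-k)\theta$, and we conclude that $\psi=0$.
\par
Now $\bq$ is a function of $\tau$ alone, and (\ref{order1}) shows
$\zeta' \in \CC(p)$. By Prop.\ \ref{first} the coefficient of $\tau^J$ in
(\ref{quadratic}) then shows $2a_2(0)\,p\,w_J' \in \CC(p)$. Put
$\xi = 1/p$. As $w_J' = u_J' + \tilde p$, we obtain $\xi'' \in \CC(p)$.
The rational function $(\xi')^2 \in \CC(x)$ has derivative $2\xi''$ with
respect to $\xi$. It therefore differs by a constant from $1/d$ times its
trace to $\CC(p)$. So $(p')^2 \in \CC(p)$, and Lemma \ref{coverLemma}
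gives $d=1$ and $n=5$. \hfill $\Box$
\par
\medskip
{\bf Proof of Thm.\ \ref{mainTHM}:} A primitive Teichm\"uller curve in
$\Omega_n$ has $K \neq \QQ$, and all its fibres are primitive. If
$n \geq 6$ it has a non-exceptional critical point by Prop.\
\ref{excProp}. By Prop.\ \ref{rigidProp} it is generated by one of the
listed polygons.
\par
Conversely, each of the polygons has an automorphism that multiplies
$\omega$ by a root of unity of order at least $4g$. So its periods do not
form a lattice and it is not a torus cover. By \cite{Mo06b} Thm.\ 2.6, a
Veech surface that is not a torus cover has a unique primitive quotient,
and the affine group of the quotient contains the original one. Thus the
quotient, of genus $g_0 \geq 2$ say, has an automorphism of order at least
$4g$. Wiman's bound gives $4g \leq 4g_0+2$, so $g_0=g$ and the polygon is
primitive. The two curves in ii) are distinct, since one has two cusps and
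the other has one. \hfill $\Box$

\begin{Cor} \label{tracecor}
Up to the action of $\GL_2^+(\RR)$, a Veech surface in a hyperelliptic
component covers a torus, a Veech surface in $\Omega M_2(2)$, a regular
polygon or a double regular polygon. Its trace field is $\QQ$, real
quadratic, or $\QQ(\cos(\pi/k))$ for some $k$. In particular it is
abelian.
\end{Cor}

{\bf Proof:} Suppose $(X,\omega)$ is not a torus cover. Its primitive
quotient $(Y,\omega_Y)$ is a Veech surface of genus at least two with the
same trace field (\cite{Mo06b} Thm.\ 2.6). The map from $X$ to the
Jacobian of $Y$, based at a Weierstra\ss\ point, carries $\iota$ to $-1$,
and its image is a copy of $Y$. So $\iota$ descends to a hyperelliptic
involution of $Y$. Every zero of $\omega_Y$ is the image of a zero of
$\omega$, hence the zeros of $\omega_Y$ form one orbit of this involution.
Thus $(Y,\omega_Y)$ lies in a hyperelliptic component, and either this is
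$\Omega M_2(2)$ or Thm.\ \ref{mainTHM} applies. \hfill $\Box$

\begin{Cor} \label{densecor}
In a hyperelliptic component of genus $g \geq 3$ the
$\GL_2^+(\RR)$-orbit of a primitive pair $(X,\omega)$ is dense, unless it
contains one of the polygons of Thm.\ \ref{mainTHM}.
\end{Cor}

{\bf Proof:} By \cite{Ap19} Thm.\ 1.1 every orbit in such a component is
closed, dense, or contained in a locus of branched covers. Primitivity
excludes the last case. A closed orbit consists of Veech surfaces by
Smillie's theorem (see \cite{SW04}). \hfill $\Box$

\section{Proof of Prop.\ \ref{rigidProp}} \label{rigidproof}

We keep the notation of Section \ref{critsection} and suppose that the
critical point is not exceptional. We will show that $p$ has, up to sign,
the same expansion in the flat coordinate at all points of $Z$, to high
order. This produces a covering, which has degree one by primitivity. The
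same equations then determine the expansion.
\par
Suppose for the moment that the poles of $\zeta$ are simple, as we know
for $j \geq 2$. Then $2Z$ is the zero divisor of a polynomial $\rho$, and
we scale $p$ so that $p^2=\rho^j$. At $r \in Z$ we write
$$ \zeta = c\,z^{-1} + \zeta_1 z + \zeta_2 z^2 + \cdots, \qquad
p = p_0 z^j + \cdots, \qquad \rho = \rho_0 z^2 + \cdots, $$
with coefficients depending on $r$. From (\ref{Lag}) we get
\begin{equation} \label{uJ}
w_J \sim u_J \sim \frac{p_0\, c^J}{J}\, z^{-J}.
\end{equation}
Let $a$ be the minimum of $\ord_r \tilde p$ over $r \in Z$. By Prop.\
\ref{first} c) we have $a \geq J$.

\begin{Lemma} \label{powerLemma}
Suppose that the poles of $\zeta$ are simple and that
$\rho = \rho_0 z^2(1+O(z^{a-j+1}))$ at every point of $Z$. Then $\rho^a$
is the square of a polynomial $D$, and the polar part of $1/D$ at each
point of $Z$ is a multiple of $z^{-a}$.
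\end{Lemma}

{\bf Proof:} By (\ref{Lag}), Lemma \ref{vanish} and induction we have
$\tilde u_N=0$ for $0<N \leq a$. Moreover $\tilde u_{a+1} = \chi'$, where
$\chi = O(x^{-d})$ is non-zero and its polar parts are multiples of
$z^{-a}$. The function
$$ v = \chi' + \frac{a\,\rho'}{2\rho}\,\chi =
\rho^{-a/2}\,(\rho^{a/2}\chi)' $$
lies in $V_d$. At a point of $Z$ the hypothesis shows that
$\rho^{a/2}\chi$ is a constant plus $O(z^{a-j+1})$. So $v$ has poles of
order at most $j$, and $pv$ has no finite poles. Hence $v=0$, and $\chi$
is a constant multiple of $\rho^{-a/2}$. \hfill $\Box$
\par
\medskip
{\bf A normal form for $\zeta$}

\begin{Lemma} \label{normalform}
The poles of $\zeta$ are simple. We can choose $\beta$ and scale $\rho$ so
that $\zeta' = -1/\rho$ and $\rho = z^2(1+O(z^2))$ at every point of $Z$.
If $j=1$, then $h \geq 3d$.
\end{Lemma}

{\bf Proof:} {\em The case $j=1$.} Here $p$ might a priori have multiple
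zeros. Put $\xi = 1/p$ and scale $\beta$ so that $u_2 = -\xi'/2$. By
(\ref{Lag}) we have $p\zeta^2 \sim \xi$, that is
$(p\zeta)^2 \equiv 1 \bmod p$ in the local ring at each $r \in Z$. Hence
$$ \zeta = \epsilon\,(\xi + \eta) $$
near $r$, with a sign $\epsilon$ and a holomorphic germ $\eta$, both
depending on $r$. For $N=3$ the relation (\ref{Lag}) reads
$$ u_3 \sim \zeta u_2' + \tfrac16 (p\zeta^3)'' \sim
\epsilon\,\bigl(-\tfrac16 \xi\xi'' + \tfrac13 (\xi')^2 + \xi'\eta'
+ \tfrac12 \xi\eta''\bigr). $$
Therefore
$$ u_3 - \tfrac13 \xi'\zeta' + \tfrac16 \xi\zeta'' \sim
\tfrac23\, \epsilon\,(\xi\eta')'. $$
The left hand side lies in $V_d$. Its primitive from Lemma \ref{vanish} b)
becomes a bounded polynomial when multiplied by $p$. So the left hand side
equals $\frac23\kappa\,\xi'$ for a constant $\kappa$, and
$\epsilon\eta' \equiv \kappa \bmod p$ at all points of $Z$. Replacing
$\zeta$ by $\zeta - \kappa z$ we may assume $\kappa=0$. The polynomial
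$Y = p^2\zeta'$ then satisfies
\begin{equation} \label{Ycong}
u_3 = -\tfrac16\, \xi^3\, Y' \qquad \text{and} \qquad
Y \equiv -\epsilon\, p' \bmod p^3.
\end{equation}
Put $Y_0 = Y + \frac32\phi_3\,p^2$. Then
$v_3 = u_3 - \phi_3u_2 = -\frac16\xi^3\,Y_0'$. Since $v_3 \in V_h$ we
obtain
$$ \deg Y_0 \leq \max(0,\,3d-h). $$
\par
Suppose $h<3d$. By Prop.\ \ref{first} we have $\tilde p = Bp^2$ for a
polynomial $B$ of degree $h-2d<d$. By (\ref{Lag}) we have
$6\tilde u_3 \sim (\tilde p\,\zeta^3)'' \sim \epsilon\,(B\xi)''$. So
$6\tilde u_3 = \chi'$ with $\chi = O(x^{-d})$ and
$$ \chi - BY_0\,\xi^2 \sim \epsilon\, B'\xi. $$
The left hand side is $O(x^{-d})$ and its product with $p$ has no finite
poles. It thus equals $\gamma\xi$ for a constant $\gamma$, and
$\gamma\zeta \sim B'\xi$. The residues of $B'\xi\,\omega = dB/p$ at $Z$
add up to zero, because $\deg B<d$. By (\ref{area}) this forces
$\gamma=0$. Now $B'\xi \in V_0$ has no finite poles, so $B$ is constant
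and the critical point is exceptional. This contradiction shows
$h \geq 3d$.
\par
Hence $Y_0$ is constant. It is non-zero by (\ref{Ycong}), since $p$ does
not divide $p'$ at a zero of $p$. So (\ref{Ycong}) shows that the zeros of
$p$ are simple and that $p' = -\epsilon Y_0 + O(z^2)$. Finally $\zeta'$ is
$Y_0/p^2$ plus a constant. We take $\rho$ to be $p^2/Y_0^2$ and adjust
$\beta$.
\par
\medskip
{\em The case $j \geq 2$.} Since $u_J$ is a constant multiple of $(1/p)'$,
equation (\ref{uJ}) shows that
\begin{equation} \label{pexp}
p = p_0z^j(1+O(z^j)) \qquad \text{and that} \qquad
p_0^2\,c^J = \rho_0^j\,c^J \ \text{ does not depend on } r.
\end{equation}
For $N=J+1$ the relation (\ref{Lag}) becomes
$w_{J+1} \sim \zeta w_J' + p_0c^{J+1}z^{-J-2}$. The terms of highest order
cancel, and
$$ w_{J+1} = -p_0c^J\,(\zeta_1 z^{-J} + \zeta_2 z^{1-J}) + O(z^{2-J}). $$
Thus $\tilde p\,v_{J+1}$ has no finite poles, and $v_{J+1}=0$ by Lemma
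\ref{vanish}. Comparing with (\ref{uJ}) we find
$\zeta_1 = -\phi_{J+1}/J$ and $\zeta_2=0$ at all points of $Z$. After
changing $\beta$ we have $\zeta_1=0$ everywhere. Then
$$ \zeta = c\,z^{-1}(1+O(z^4)) \qquad \text{and} \qquad w_{J+1}=0. $$
\par
{\em Claim:} At every point of $Z$ we have $\rho = \rho_0z^2(1+O(z^3))$.
\newline
For $j \geq 3$ this follows from (\ref{pexp}). For $j=2$ and $a=3$ it
follows from (\ref{pexp}) and Lemma \ref{powerLemma}. Let $j=2$ and
$a \geq 4$. Then $p^2$ divides $\tilde p$, so $h>2d$ because the critical
point is not exceptional. Write $p = p_0z^2(1+p_2z^2+O(z^3))$. By
(\ref{Lag})
$$ w_5 \sim -\tfrac12\,(\zeta^2w_3')' + \tfrac1{120}\,(p\zeta^5)^{(4)}, $$
where $\zeta^2w_3' = -p_0c^5z^{-6}+O(z^{-2})$ and
$p\zeta^5 \sim p_0c^5(z^{-3}+p_2z^{-1})$. Together with (\ref{uJ}) this
shows that $v_5=\chi'$ with $\chi = O(x^{-h})$ and
$$ \chi = -\tfrac1{20}\,p_0\,c^5\,p_2\,z^{-4} + O(z^{-2}). $$
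So $p^2\chi$ is a polynomial that vanishes at infinity. Hence $\chi=0$ and
$p_2=0$, which proves the claim.
\par
Now $\rho\zeta' = -c\rho_0\,(1+O(z^3))$ at each point of $Z$, and
$\rho\zeta'$ is a polynomial of degree at most $\deg\rho$. The function
$(\rho\zeta')'/\rho$ lies in $V_0$ and has no finite poles. So
$\rho\zeta'$ is constant and $c\rho_0$ does not depend on $r$. By
(\ref{pexp}) neither do $c$ and $\rho_0$, and we scale both to be $1$.
\hfill $\Box$
\par
\medskip
{\bf Comparing the points of $Z$}
\newline
We fix the normalization of Lemma \ref{normalform}, with $p^2=\rho^j$ as
before. At $r \in Z$ let $t$ be the local square root of $\rho$ with
$t'(r)=1$. It is a local coordinate, and $p = \varepsilon t^j$ for a sign
$\varepsilon$ depending on $r$. By Prop.\ \ref{first} a) and (\ref{uJ}) we
have $u_J = \varepsilon\,t'/(Jt^J)$. We introduce the expansions
\begin{equation} \label{coeffs}
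(t')^2 = 1 + \sum_{m \geq 2} b_mt^m, \qquad
\frac{\tilde p}{p} = \sum_{m>2J} q_mt^{m-2J}, \qquad
v_N = \varepsilon\,t' \sum_{i \leq N} c_{N,i}\,t^{-i} \quad (N>J).
\end{equation}
The bound $i \leq N$ comes from (\ref{local}), and $i$ may be negative. We
put $b_0=1$. All other coefficients outside the indicated ranges are zero.
\par
We give $b_m$ and $q_m$ the {\em weight} $m$. We give $c_{N,i}$ the weight
$2N-i-J$ and $\phi_N$ the weight $2(N-J)$. From now on `coefficient' means
one of these quantities of positive weight. A coefficient is {\em uniform}
if it has the same value at all points of $Z$. The involution $\iota$
carries the coordinate $t$ at $r$ to minus the coordinate at $\iota(r)$.
So passing from $r$ to $\iota(r)$ multiplies a coefficient of weight $m$
by $(-1)^m$. In particular {\em uniform coefficients of odd weight are
zero}.
\par
Let $\nu$ be the largest integer such that some non-zero polynomial of
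degree at most $h$ vanishes to order at least $\nu$ at all points of $Z$.
Then $\nu \geq a \geq J$. Moreover $\nu \geq 3$, where for $j=1$ we use
$p^3$ and Lemma \ref{normalform}.

\begin{Lemma} \label{globalLemma}
a) Let $N>J$. If the $c_{N,i}$ with $i>\nu$ are uniform, then $c_{N,i}=0$
for all $i \leq \nu$.
\newline
b) If the $b_m$ with $m \leq 2J$ are uniform, then
$q_m = (1-\frac{m}{2J})\,b_m$ for all $m>2J$.
\end{Lemma}

{\bf Proof:} a) Let $i_0$ be the least integer with $i_0>\nu$ and
$i_0 \equiv J \bmod 2$. A uniform $c_{N,i}$ vanishes unless
$i \equiv J \bmod 2$. So the terms of $v_N$ with $i>\nu$ are the local
expansion of the global odd function
$$ v^* = \frac{p\,\rho'}{2\rho} \sum_{i \geq i_0}
c_{N,i}\,\rho^{(1-j-i)/2}. $$
We have $v^* \in V_k$, where $k$ is the degree of the polynomial
$p\,\rho^{(i_0-J)/2}$. This polynomial vanishes to order
$i_0-1 \geq \nu$ on $Z$. Hence some non-zero polynomial of degree at most
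$\min(k,h)$ vanishes to order at least $\nu$ on $Z$. The difference
$v_N-v^*$ lies in $V_{\min(k,h)}$ and has poles of order at most $\nu$. It
is zero by Lemma \ref{vanish}.
\par
b) From $t'' = \frac12\sum m\,b_mt^{m-1}$ we get
$$ u_J' = -p \sum_{m \geq 0} \Bigl(1-\frac{m}{2J}\Bigr)\,b_m\,t^{m-2J}. $$
By hypothesis the terms with $m \leq 2J$ define a rational function $G$ of
$x$ with $G=O(x^d)$. Then $w_J'-G = u_J'-G+\tilde p$ is a polynomial of
degree at most $d$ by Lemma \ref{growth}. It vanishes on $Z$ to higher
order than $p$, so it is zero. \hfill $\Box$
\par
\medskip
Next we turn (\ref{local}) into equations for the coefficients. For
integers $A,m \geq 2$ let
$$ E(t) = \frac{t^{m+A}}{m+A} - \frac{t^{m-A}}{A} -
\Bigl(\frac{t^{m+1}}{m+1} - \frac{t^{m-1}}{m-1}\Bigr)\,
\frac{t^A-t^{-A}}{t-t^{-1}}, $$
and let $e_i(A,m)$ be the coefficient of $t^i$ in $E(t)-E(1/t)$. The
exponents that occur in $E$ are among $m-A, m-A+2, \ldots, m+A$. The first
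has coefficient $\frac1{m-1}-\frac1A$, the last has coefficient
$\frac1{m+A}-\frac1{m+1}$, and the others have coefficient
$\frac1{m-1}-\frac1{m+1}$. In particular $e_{A-m} = \frac1A-\frac1{m+1}$
if $m<A$. We read off that
\begin{equation} \label{nonzero}
e_i(A,m) \neq 0 \qquad \text{if} \quad i \equiv m+A \bmod 2
\quad \text{and} \quad \max(2,|m-A|) \leq i \leq m+A.
\end{equation}

\begin{Lemma} \label{symLemma}
Let $m,i \geq 1$ be such that $N=(m+J+i)/2$ is an integer. Then at every
point of $Z$
\begin{equation} \label{recursion}
c_{N,i} - c_{N-i,-i} + \delta_{i,J}\,\frac{\phi_N}{J} =
-\frac{b_m}{2}\,e_i(J,m) + \delta_{i,m-J}\,\frac{q_m}{i} + \Pi_{m,i}.
\end{equation}
Here $\Pi_{m,i}$ is a polynomial without constant term in the coefficients
of weight less than $m$, and this polynomial is the same for all points of
$Z$. For $m=1$ the term with $b_m$ is omitted.
\end{Lemma}

{\bf Proof:} Substitute $\tau=ts$. We have $dz = dt/t'$ and
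$d\zeta = -dz/t^2$, and we choose $\zeta$ without constant term in $t$.
Then $z+\tau\zeta = t+s+\sum_{m \geq 2}G_m$ in $\CC[[t,s]]$, where $G_m$
is homogeneous of degree $m+1$ and
$$ G_m = -\frac{b_m}{2}\Bigl(\frac{t^{m+1}}{m+1} -
\frac{\tau\,t^{m-1}}{m-1}\Bigr) + \cdots. $$
In this proof the dots stand for universal polynomial expressions without
constant term in the coefficients of weight less than $m$. Up to a
function of $\tau$, which we absorb into $U$, the series $\varepsilon w$
equals
$$ \int_0 t^j\,dz + \phi(\tau)\Bigl(\frac{t'}{Jt^J} +
\int_0 \sum_m q_mt^{m-J-1}\,dz\Bigr) +
t'\sum_{N,i}c_{N,i}\,\tau^Nt^{-i}. $$
This is an element $(t^J+s^J)/J + \sum_{m \geq 1}W_m$ of $\CC[[t,s]]$,
with $W_m$ homogeneous of degree $J+m$. For $s=1/t$ we have
$$ W_m = -\frac{b_m}{2}\Bigl(\frac{t^{m+J}}{m+J}-\frac{t^{m-J}}{J}\Bigr)
+ \frac{q_m\,t^{m-J}}{m-J} + \frac{\phi_{J+m/2}}{J}\,t^{-J}
+ \sum_{2N-i=m+J} c_{N,i}\,t^{-i} + \cdots, $$
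where the second term is absent for $m \leq 2J$ and the third for odd $m$.
\par
By (\ref{local}) the series equals $U(\tau,z+\tau\zeta)$ for some power
series $U$. Decompose $U=\sum U_k$ into weighted homogeneous parts, where
the two variables have degrees $2$ and $1$. The lowest part satisfies
$U_J(ts,t+s) = (t^J+s^J)/J$. Its derivative in the second variable is
$(t^J-s^J)/(t-s)$. Comparing terms of degree $J+m$ gives, by induction on
$m$,
\begin{equation} \label{symmetric}
U_{J+m}(ts,t+s) = W_m - G_m\,\frac{t^J-s^J}{t-s} + \cdots.
\end{equation}
The left hand side is symmetric in $t$ and $s$. We put $s=1/t$ and equate
the coefficients of $t^i$ and $t^{-i}$ on the right. \hfill $\Box$
\par
\medskip
We call $i$ {\em admissible} for $m$ if
$$ i \equiv m+J \bmod 2 \qquad \text{and} \qquad
\max(2,|m-J|) \leq i \leq \min(\nu,m+J). $$
Since $\nu \geq \max(3,J)$, for each $m$ with $2 \leq m \leq \nu+J$ one of
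the numbers $|m-J|$ and $|m-J|+2$ is admissible.

\begin{Lemma} \label{uniformLemma}
a) All coefficients of weight at most $\nu+J$ are uniform.
\newline
b) Suppose that they are not all zero, and let $m$ be the least weight of
a non-zero one. Then $b_m \neq 0$, the only admissible index for $m$ is
$J$, and $\nu \leq J+1$.
\end{Lemma}

{\bf Proof:} Let $m \leq \nu+J$ and suppose that the coefficients of
weight less than $m$ are uniform. If $c_{N,i}$ has weight $m$ and
$i \leq \nu$, then all $c_{N,k}$ with $k>\nu$ have smaller weight. So
$c_{N,i}=0$ by Lemma \ref{globalLemma} a). In particular the term
$c_{N-i,-i}$ in (\ref{recursion}) vanishes. If $m>2J$, Lemma
\ref{globalLemma} b) expresses $q_m$ through $b_m$. Hence
(\ref{recursion}) takes the form
\begin{equation} \label{recursion2}
c_{N,i} + \delta_{i,J}\,\frac{\phi_N}{J} = \lambda_i\,b_m + \Pi_{m,i}.
\end{equation}
Here $\lambda_i = -\frac12e_i(J,m)$, except that for $m>2J$ we have
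$$ \lambda_{m-J} = -\frac12\Bigl(\frac1{m-1}-\frac1J\Bigr) +
\frac{2J-m}{2J(m-J)} = \frac12\Bigl(\frac1{m-J}-\frac1{m-1}\Bigr)
\neq 0. $$
By (\ref{nonzero}) we thus have $\lambda_i \neq 0$ whenever $m \geq 2$ and
$i$ is admissible. For such $i$ we have $c_{N,i}=0$, so (\ref{recursion2})
shows that $b_m$ is uniform. This also holds for $m=1$, as $b_1=0$. Then
$q_m$ is uniform, and by (\ref{recursion2}) so are the $c_{N,i}$ of weight
$m$ with $i>\nu$. This proves a) by induction.
\par
In b) all $\Pi_{m,i}$ are zero. If $b_m$ were zero, then $q_m=0$, and
(\ref{recursion2}) for $i=J \leq \nu$ and for $i>\nu$ would show that all
coefficients of weight $m$ vanish. So $b_m \neq 0$ and $m \geq 2$. By
(\ref{recursion2}) no index $i \neq J$ is admissible. Hence $J$ is
admissible. If $\nu \geq J+2$, then $J+2$ would be admissible too.
\hfill $\Box$
\par
\medskip
{\bf Proof of Prop.\ \ref{rigidProp}:} We first check that $\rho^\nu$ is
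the square of a polynomial $D$. If $\nu=J+1$ we take $D=p\rho$. If
$\nu=J$, then $a=J$ and Lemma \ref{powerLemma} applies by Lemma
\ref{normalform}. If $\nu \geq J+2$, then $b_m=q_m=0$ for
$1 \leq m \leq \nu+J$ by Lemma \ref{uniformLemma}. This gives $a=\nu$, and
Lemma \ref{powerLemma} applies again.
\par
Let $\ell$ be the number of distinct roots of $\rho$ on the $x$-line. By
the definition of $\nu$ we have $0 \leq h-\deg D<\ell$. Put $M=\nu+J+1$
and $T=p\rho D$, so that $T^2=\rho^M$. The function
$(t')^2 = (\rho')^2/4\rho$ is a polynomial of degree
$n-2+\deg\rho = h+d+\deg\rho$. By Lemma \ref{uniformLemma} a) the $b_m$
with $m<M$ are uniform, and they vanish for odd $m$. Therefore
\begin{equation} \label{finalid}
(t')^2 = \sum_{0 \leq m<M} b_m\,\rho^{m/2} + TQ
\end{equation}
for a non-zero polynomial $Q$ of degree $h-\deg D<\ell$.
\par
We take the differential of (\ref{finalid}) near a finite point outside
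$Z$, using any branch $t$ of $\sqrt\rho$. The left hand side gives
$2t''\,dt$. Since $dt$ and $dT$ are holomorphic multiples of $d\rho$ and
$T$ does not vanish, $dQ/d\rho = Q_x/\rho_x$ is regular there. But
$\rho_x$ has $\ell-1$ roots outside the roots of $\rho$, counted with
multiplicity, whereas $\deg Q<\ell$. So $Q$ is constant.
\par
If $M$ is even, (\ref{finalid}) shows $(\rho')^2 \in \CC[\rho]$. If $M$ is
odd, then $\rho=\pi^2$ for a polynomial $\pi$, and
$(\pi')^2 \in \CC[\pi]$. Fix a point of $Z$. By Lemma \ref{coverLemma} we
may change the coordinate $x$ affinely so that
$$ x=t^2 \quad \text{if $M$ is even}, \qquad\qquad
x=t \quad \text{if $M$ is odd}. $$
If $b_m=0$ for $0<m<M$, then $y=x'$ satisfies $y^2 = 4x(1+b_Mx^{M/2})$ or
$y^2=1+b_Mx^M$ respectively. After scaling, these are the two curves in
the proposition.
\par
It remains to exclude that $b_m \neq 0$ for some $m$ with $0<m<M$. Take
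the least such $m$. By Lemma \ref{uniformLemma} b) we have
$\nu \in \{J,J+1\}$, and $J$ is the only admissible index for $m$. So $m$
is even and $m \leq 2J$. If $j \geq 3$, then $m=2J$, since otherwise $J-2$
would be admissible.
\par
Because $h=\deg D$, the function $\tilde p$ is a polynomial in $t$ of
degree $\nu$. It is divisible by $t^J$. If $\nu=J+1$, then $M$ is even, so
that $p$ and $\tilde p$ are even in $t$. In both cases $\tilde p$ is
therefore a constant multiple of $t^\nu$. The value $j=1$ is impossible,
as it would give $\nu=3=J+1$ with $p$ odd in $t$. The pair
$(j,\nu)=(2,4)$ is the exceptional case. Hence $j \geq 3$ or
$(j,\nu)=(2,3)$.
\par
Put $A=\nu+1$. We apply the computation of Lemma \ref{symLemma} to
$\tilde u$. As in Lemma \ref{powerLemma} we have $\tilde u_N=0$ for
$0<N<A$. For $N \geq A$ the form $\tilde u_N\,\omega$ is a rational
differential on the $x$-line that has no pole outside $x=0$ and is
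$O(x^{-d-1})\,dx$. Since $x^d=t^j$, the series $\tilde u$ equals, up to a
constant factor and an additive constant,
$$ \int_0 t^{A-1}\,dz + t'\sum_{N \geq A}\ \sum_{j<i \leq N}
\tilde c_{N,i}\,\tau^Nt^{-i}. $$
Its part of lowest degree in $\CC[[t,s]]$ is symmetric by (\ref{local}),
hence equal to $(t^A+s^A)/A$. As $b_k=0$ and $G_k=0$ for $0<k<m$, equation
(\ref{symmetric}) holds with $A$ in place of $J$ and without the dotted
terms. It says that
$$ -\frac{b_m}{2}\,E(t) + \sum_{2N-i=m+A}\tilde c_{N,i}\,t^{-i} $$
is invariant under $t \mapsto 1/t$. The sum contains only indices $i>j$.
Consequently
$$ e_i(A,m)=0 \qquad \text{for} \quad 1 \leq i \leq j. $$
If $j \geq 3$, this contradicts (\ref{nonzero}) for
$i=m-A \in \{j-1,j\}$. If $(j,\nu)=(2,3)$, then $A=4$ and
$m \in \{2,4,6\}$, and it contradicts (\ref{nonzero}) for $i=2$.
\hfill $\Box$

\end{document}
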